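# The existence of embeddings of $n$-manifolds in $\mathbb R^{2n-2}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\alpha(n)$ be the number of ones in the binary expansion of $n$. We prove that every closed smooth $n$-manifold embeds in $\mathbb R^{2n-2}$ if and only if $\alpha(n)\ge 3$. For example, every closed $7$-manifold embeds in $\mathbb R^{12}$.

This establishes the embedding conjecture for $\alpha(n)=3$, its first open case, and hence in all dimensions $n\le 14$. In addition, we prove the same embedding theorem for piecewise linear manifolds.

## 1. Introduction

Let $M$ be a closed smooth $n$-manifold. The *embedding conjecture* asserts that $M$ embeds in $\mathbb R^{2n-\alpha(n)+1}$; see Gitler [10] and the surveys [4, 24]. The corresponding statement for immersions in $\mathbb R^{2n-\alpha(n)}$ is a theorem of Cohen [3], and Brown [2] showed that $M$ is at least cobordant to a manifold which embeds as conjectured.

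For $\alpha(n)=1$ the conjecture is Whitney's theorem [23]. For $\alpha(n)=2$ it follows from the work of Haefliger and Hirsch [12] and Massey [16] when $n\ge5$, and its proof for $n=3$ was completed by Rokhlin and by Wall [21]. Embeddings in $\mathbb R^{2n-2}$ have been obtained under extra hypotheses on $M$, such as connectivity or the vanishing of low Stiefel–Whitney classes (see for instance [1, 12, 20, 24]). As far as we know, the conjecture has remained open for every $n$ with $\alpha(n)\geq3$. Here we prove it for all $n$ with $\alpha(n)=3$.

### 1.1. Statement of results

**Theorem 1.1.** *Every closed smooth $n$-manifold embeds smoothly in $\mathbb R^{2n-2}$ if and only if $\alpha(n)\ge3$.*

No assumption is made on orientability or on the fundamental group. Together with the results above and the examples of Section 1.2, this gives

**Corollary 1.2.** *If $\alpha(n)\le 3$, and in particular if $n\le14$, then $2n-\alpha(n)+1$ is the least dimension of a Euclidean space in which all closed smooth $n$-manifolds embed.* ∎

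The proof does not use Cohen's theorem, and it uses the normal bundle only through its spherical fibration. It therefore also yields

**Theorem 1.3.** *If $\alpha(n)\ge3$, then every closed PL $n$-manifold has a PL embedding in $\mathbb R^{2n-2}$.*

*Remark 1.4.* We do not prove the conjecture for $\alpha(n)\ge4$. In the first remaining case, $n=15$, it predicts $\mathbb R^{27}$, while Theorem 1.1 gives $\mathbb R^{28}$.

### 1.2. Some examples

If $M$ embeds in $\mathbb R^{n+k}$, then its normal Stiefel–Whitney classes $\bar w_i$ vanish for $i\ge k$. Write $n=\sum 2^{e_i}$ with the $e_i$ distinct. The product of the spaces $\mathbb RP^{2^{e_i}}$ has $\bar w_{n-\alpha(n)}\neq0$, so it does not embed in $\mathbb R^{2n-\alpha(n)}$. This proves the "only if" part of Theorem 1.1 and the lower bound in Corollary 1.2.

The secondary obstruction described below does not vanish for trivial reasons. For example, it lies in a non-zero group for $\mathbb RP^n$ with $n\equiv3 \bmod 4$, by Lemma 4.4.

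### 1.3. The outline of the proof

*From now on $\alpha(n)\ge3$, so that $n\ge7$, and $c=n-2$.* We may assume that $M$ is connected.

By Haefliger's theorem, $M$ embeds in $\mathbb R^{2n-2}$ exactly when a stable cohomotopy Euler class vanishes. This class consists of a primary and a secondary obstruction. The primary obstruction vanishes because of the instability of the Steenrod squares.

The secondary obstruction is a linear function $x\mapsto\mathfrak o(M,x)\in\mathbb Z/2$ on a subspace $\mathcal D(M)\subset H^1(M;\mathbb Z/2)$. Our main step is to show that $\mathfrak o(M,x)$ depends only on the image of the fundamental class under
$$(\bar w_1,\bar w_2,x)\colon M\to K(\mathbb Z/2,1)\times K(\mathbb Z/2,2)\times\mathbb RP^\infty .$$
The difficulty is that the condition $x\in\mathcal D(M)$ does not hold on the target.

We then show that this condition forces nearly all the relevant characteristic numbers to vanish. The two possible exceptions are realised by $\mathbb RP^n$ and $\mathbb RP^2\times\mathbb CP^{(n-2)/2}$, both of which embed.

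### 1.4. Remarks on the method

The Euler class formulation of Haefliger's theorem is well known; see Larmore [15], Crabb [5] and Melikhov [17]. Its description through the equivariant square of the collapse map is close to the work of Crabb and Ranicki [6] and of Klein and Williams [14]. Lemma 2.1(a) is Massey's argument [16], and the primary obstruction was studied by Bausum [1]. Pairing an obstruction with a one-dimensional class, and treating the result as a bordism invariant over $\mathbb RP^\infty$, is a technique used by Crowley and Yang [7, §3.4] for stable complex structures.

### 1.5. Organisation

Section 2 sets up the obstruction. Section 3 treats its primary part and Section 4 its secondary part.

## 2. The obstruction to embedding

Cohomology has $\mathbb Z/2$ coefficients unless others are shown. We write $\rho$ for reduction mod $2$, $\beta$ for Bocksteins with (twisted) integral values, and $\chi$ for the conjugation of the Steenrod algebra.

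### 2.1. Preliminaries

**Lemma 2.1.**

(a) *If $\alpha(m)>d$, then every Steenrod operation of degree $m-d$ vanishes on $d$-dimensional classes.*

(b) *There is a Steenrod operation $\Phi$ such that $\chi Sq^{n-3}=\Phi Sq^1$ on $3$-dimensional classes.*

(c) *If $n$ is odd, there is a Steenrod operation $\Phi'$ such that $\chi Sq^{n-3}y=\Phi Sq^1y+(\Phi'y)^2$ for all $4$-dimensional classes $y$.*

*Proof.* An operation vanishes on $d$-dimensional classes if and only if it kills $x_1\cdots x_d\in H^*((\mathbb RP^\infty)^d)$. Its value on this class is a symmetric sum of monomials whose exponents are powers of $2$. This proves (a), and also (b) when $\alpha(n)>3$.

Let $n=2^a+2^b+2^e$ with $a<b<e$. There is only one non-zero such sum of degree $n$ in three variables, so it suffices to find $\Phi$ with $\Phi Sq^1(x_1x_2x_3)\ne0$ in degree $n$. Apply the Milnor coaction $x\mapsto\sum x^{2^i}\zeta_i$ to $Sq^1(x_1x_2x_3)$. With $\zeta_{-1}=0$, the coefficient of $x_1^{2^a}x_2^{2^b}x_3^{2^e}$ is
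$$\zeta_{a-1}^2\zeta_b\zeta_e+\zeta_a\zeta_{b-1}^2\zeta_e+\zeta_a\zeta_b\zeta_{e-1}^2\ne0 .$$
This proves (b).

By (b), $\chi Sq^{n-3}+\Phi Sq^1$ is a sum of admissible monomials of excess at least $4$. On a $4$-dimensional class each of these gives zero or the square of a Steenrod operation, which proves (c). ∎

For a connected space $K$, let $SK=(K\times K)_{hC_2}$ be the Borel construction of the swap $\tau$, and let $\Delta K=K\times BC_2\subset SK$. For disconnected $K$, let $SK$ and $\Delta K$ be the disjoint unions of these spaces over the components. Set
$$H_S^*(K)=H^*(SK),\qquad H^*_\Delta(K)=H^*(\Delta K)=H^*(K)[t],\qquad H_Q^*(K)=H^*(SK,\Delta K).$$
Here $t=w_1(L)$ for the line bundle $L$ over $BC_2$. Let $\delta\colon H^{*}_\Delta\to H^{*+1}_Q$ be the coboundary. Let $\operatorname{res}$ and $\operatorname{tr}$ be the pull-back and transfer of the double cover of $SK$.

By Steenrod's computation [19, Ch. VII–VIII], every class in $H^m_S(K)$ has the form $\operatorname{tr}z+\sum_dP(y_d)t^{m-2d}$ with $y_d\in H^d(K)$, where $P$ is the external square. Moreover
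$$
\begin{gathered}
t\operatorname{tr}z=0,\qquad \operatorname{res}\operatorname{tr}z=(1+\tau)z,\qquad \operatorname{res}P(y)=y\otimes y,\\
(\operatorname{tr}z)|_\Delta=0,\qquad P(y_d)|_\Delta=y_dt^d+Sq^1y_d\,t^{d-1}+\dots+y_d^2 .
\end{gathered}\tag{2.1}
$$
Hence the classes which vanish on $\Delta K$ are exactly the transfers. It follows that $tH_Q^*\subset\operatorname{im}\delta$, and that a class in $H^*_S$ is determined by $\operatorname{res}$ together with its restriction to $\Delta K$. We put $y^+=\operatorname{tr}(y\otimes1)$.

For $K$ connected and $x\in H^1(K)$, there is a unique $\xi\in H^1_Q(K)$ which maps to $x^+$, and $x\mapsto\xi$ is an isomorphism. We have
$$t\xi=\delta x.\tag{2.2}$$
It is enough to check this for $K=\mathbb RP^\infty$, where $t\xi$ is $0$ or $\delta x$. By the Gysin sequence, the kernel of $t$ on $H_Q^1$ is $\operatorname{tr}H^1(K\times K,K)$. This is spanned by $\operatorname{tr}\operatorname{res}\xi=0$, so $t\xi\neq0$.

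### 2.2. The classes $\theta_j$

Let $E$ be a parametrised spectrum over a complex $K$, and let $Y(K,E)$ be its colimit. Let $\widetilde Q$ be the cofibre of the $C_2$-equivariant diagonal
$$\widetilde D=Y(K,E\wedge E)\longrightarrow Y(K,E)\wedge Y(K,E).$$
With $\sigma$ the sign representation, define
$$Q_j=(S^{j\sigma-j}\wedge\widetilde Q)_{hC_2},\qquad D_j=(S^{j\sigma-j}\wedge\widetilde D)_{hC_2}.$$
There is a connecting map $b\colon Q_j\to\Sigma D_j$, and the inclusion $S^0\subset S^\sigma$ induces $a\colon Q_j\to\Sigma Q_{j+1}$.

If $K$ is finite, then $\widetilde Q$ is built from finitely many induced spectra, because $\tau$ acts freely off the diagonal. So the norm map identifies its homotopy orbits with its homotopy fixed points, also after smashing with $S^{j\sigma}$. Sending $u$ to the image of $a^{n+j}(u\wedge u)$ therefore defines pointed maps
$$\theta_j\colon\Omega^{\infty+n}Y(K,E)\to\Omega^{\infty+n-j}Q_j\qquad(j\ge-n),$$
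natural in $(K,E)$, with $a\theta_j=\theta_{j+1}$. For infinite $K$ we take the colimit over finite subcomplexes. Passing to homotopy fibres, $\theta_j$ is also defined on relative homotopy classes of degree $n+1$.

Let $\nu$ be a stable spherical fibration of formal dimension $0$, with parametrised spectrum $S^\nu$, and put $\omega=w_1(\nu)$. For $E=S^\nu$ and $K$ connected, $Q_j$ is the Thom spectrum of $V_j=\nu\times\nu+jL-j$ over the pair $(SK,\Delta K)$. Its orientation system $\mathbb Z_j$ has monodromy $\omega^++jt$. We denote the mod $2$ Thom classes of $\nu$ and $V_j$ by $U$ and $U_j$.

Let $h$ denote the Hurewicz homomorphism followed by the Thom isomorphism. Both $h$ and the Thom classes are defined for any $E$ with a map to the twisted Eilenberg–Mac Lane spectrum $H\mathbb Z^\omega$. Since $a$ induces the cap product with the twisted Euler class $\beta(1)$ of $L$,
$$h(a\theta)=\beta\rho h(\theta),\qquad \rho h(a\theta)=t\cap\rho h(\theta).\tag{2.3}$$

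Now let $\nu$ be the normal fibration of the smooth or PL manifold $M$. Let $u\in\pi_nY(M,S^\nu)$ be the Pontryagin–Thom collapse or its negative, and write $\theta_j(M)=\theta_j(u)\in\pi_{n-j}Q_j(M)$.

**Lemma 2.2.** *If $M$ embeds in $\mathbb R^{n+j}$, then $\theta_j(M)=0$. If $\theta_c(M)=0$, then $M$ embeds in $\mathbb R^{2n-2}$, smoothly or piecewise linearly respectively.*

*Proof.* Remove an open invariant regular neighbourhood of the diagonal from $M\times M$, and let $C$ be the quotient by $\tau$. This is a compact connected $2n$-manifold with stable tangent fibration $n+nL-\nu\times\nu$. By excision and Atiyah duality, $\pi_{n-j}Q_j(M)$ is the stable cohomotopy group of $C$ twisted by $(n+j)L$, and $a$ is multiplication by the Euler class of $L$.

The class $h\theta_{-n}(M)$ transfers to the fundamental class of $M\times M$. So $\theta_{-n}(M)\in\pi^0(C)$ has degree $\pm1$ and is a unit. Hence $\theta_j(M)=0$ if and only if the stable cohomotopy Euler class of $(n+j)L$ vanishes.

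An embedding $f$ gives the nowhere zero section $f(p)-f(q)$ of $(n+j)L$, which proves the first statement. For $N=2n-2$ we have $\dim C\le 2N-3$, so the Euler class is the only obstruction to a nowhere zero section of $NL$ [5]. Such a section gives an equivariant map from the deleted product of $M$ to $S^{N-1}$. Since $2N\ge3(n+1)$, the theorems of Haefliger [11] in the smooth case and Weber [22] in the PL case then provide an embedding in $\mathbb R^N$. ∎

**Lemma 2.3.** *Let $W$ be a homotopy class of degree $m=n$, or a relative homotopy class of degree $m=n+1$, with coefficients $E$ mapping to $H\mathbb Z^\omega$. Let $Z=\sum_d y_dt^{m-j-1-d}$, where the $y_d$ are absolute, respectively relative, classes of degree $d$. Then*
$$\langle Z,\rho h\,b\theta_j(W)\rangle=\sum_d\langle\chi Sq^{m-d}y_d,\rho hW\rangle .$$

*Proof.* We may assume that $K$ is finite. Then $\widetilde D^{tC_2}\to(Y\wedge Y)^{tC_2}$ is an equivalence. Comparing the norm cofibre sequences, $b\theta_j(u)$ is, up to sign, the image of $u\wedge u$ under
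$$(Y\wedge Y)^{tC_2}\simeq\widetilde D^{tC_2}\to\Sigma^{j+1}D_j .$$
The map sending $u$ to the Tate class of $u\wedge u$ is the infinite loop map of the Tate diagonal [18, §III.1]. The Tate diagonal is a transformation of exact functors, so it is induced by the Tate diagonals of the fibres of $E$. Thus $b\theta_j$ is the infinite loop map of a map $T\colon Y\to\Sigma^{j+1}D_j$ which is defined fibrewise.

For $H=H\mathbb Z/2$, the composite $H\to(H\wedge H)^{tC_2}\to H^{tC_2}$ is the total Steenrod square [18, Theorem IV.1.15]. Therefore
$$T^*(yt^iU_j)=y\cdot Sq^{j+1+i}U .$$
By the Cartan formula, $y\cdot Sq^kU$ and $\chi Sq^ky\cdot U$ differ by values of Steenrod operations of positive degree. These vanish on the spherical class $W$. ∎

## 3. The primary obstruction vanishes

**Theorem 3.1.** *For every closed connected $n$-manifold $M$ with $\alpha(n)\geq3$, we have $h\theta_c(M)=0$.*

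*Proof.* It suffices to pair $h\theta_c$ with an arbitrary class $g\in H^2_Q(M;\mathbb Z_c\otimes\mathbb Q/\mathbb Z)$. Put $\Gamma=\rho\beta g$ and write $t\Gamma=\delta Z$ with $Z=\sum_{d\le3}y_dt^{3-d}$. By (2.3) and Lemmas 2.3 and 2.1,
$$\langle g,h\theta_c\rangle=\tfrac12\langle t\Gamma,\rho h\theta_{c-2}\rangle=\tfrac12\langle\Phi Sq^1y_3,[M]\rangle .$$

As $\Gamma$ lifts to $\mathbb Z_c$, it is killed by $Sq^1+\omega^++ct$. Consequently
$$\delta\big((Sq^1+(c+1)t)Z\big)=0.\tag{3.1}$$
So $(Sq^1+(c+1)t)Z$ extends over $SM$. Comparing its coefficient of $t^0$ with (2.1) gives $Sq^1y_3=y^2$ for some $y\in H^2(M)$. Then $\Phi Sq^1y_3=\Phi Sq^2y=0$ by Lemma 2.1(a). ∎

## 4. The secondary obstruction

The spectrum $Q_c(M)$ has no homotopy below degree $1$. Hence there is an exact sequence
$$H_3(Q_c;\mathbb Z)\xrightarrow{Sq^2_*\rho}H_1(Q_c;\mathbb Z/2)\xrightarrow{\ \eta\ }\pi_2Q_c\to H_2(Q_c;\mathbb Z).$$
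By Theorem 3.1, $\theta_c(M)=\eta\gamma$ for some $\gamma\in\pi_1Q_c$. For $x\in H^1(M)$, define $r\in H^3_Q(M)$ by $Sq^2(\xi U_c)=rU_c$. Set
$$\mathcal D(M)=\{x\mid r\text{ vanishes on }H_3(SM,\Delta M;\mathbb Z_c)\},\qquad\mathfrak o(M,x)=\langle\xi,h\gamma\rangle .$$
By exactness, $\mathfrak o(M,x)$ is well defined for $x\in\mathcal D(M)$, and $\theta_c(M)=0$ if and only if it vanishes for all such $x$. In view of Lemma 2.2, Theorems 1.1 and 1.3 follow from

**Theorem 4.1.** *We have $\mathfrak o(M,x)=0$ for all $x\in\mathcal D(M)$.*

Let $R=\tau_{\le1}S$ be the first Postnikov stage of the sphere spectrum. The classes $\omega=w_1$ and $v=w_2$ identify $B_0=BGL_1(R)$ with $K(\mathbb Z/2,1)\times K(\mathbb Z/2,2)$. Put $B=B_0\times\mathbb RP^\infty$, and let $R^\nu$ be the tautological parametrised spectrum over $B$. The normal fibration and $x$ define a map $(M,S^\nu)\to(B,R^\nu)$. Let
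$$[M,x]\in H_n(B;\mathbb Z^\omega)$$
be the image of $h(u)$. Replacing $u$ by $-u$ changes its sign.

**Proposition 4.2.** *Let $(M_i,x_i)$ be finitely many closed connected $n$-manifolds with one-dimensional classes, each assigned one of the following types:*

(a) *$x_i\in\mathcal D(M_i)$;*

(b) *$\beta r=0\in H^4_Q(M_i;\mathbb Z_c)$, and $M_i$ embeds in $\mathbb R^{2n-3}$.*

*If $\sum[M_i,x_i]=0$, then the sum of $\mathfrak o(M_i,x_i)$ over the pairs of type (a) is zero.*

Let $N=\mathbb RP^n$ if $n\equiv3\bmod4$, and $N=\mathbb RP^2\times\mathbb CP^{(n-2)/2}$ if $n\equiv2\bmod4$. Let $x_N\in H^1(N)$ be the non-zero class.

**Proposition 4.3.** *Let $x\in\mathcal D(M)$. Then either $[M,x]=[M,0]$, or $n\equiv2,3\bmod4$ and $[M,x]-[M,0]=[N,x_N]-[N,0]$.*

**Lemma 4.4.** *If $n\equiv3\bmod4$, then $(N,x_N)$ is of type (a) and $\mathfrak o(N,x_N)=0$. If $n\equiv2\bmod 4$, then $(N,x_N)$ is of type (b).*

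*Proof of Theorem 4.1 modulo Propositions 4.2 and 4.3 and Lemma 4.4.* A pair with $x=0$ is of type (a) and has $\mathfrak o=0$. Apply Proposition 4.2 to the relation given by Proposition 4.3. By Lemma 4.4, the only term which remains is $\mathfrak o(M,x)$. ∎

### 4.1. The classes $r$ and $s$

The map $BO\to B_0$ is $4$-connected. Hence the components $q_1,q_2,q_3$ of
$$q=(1+x^+)\,w(V_c)$$
are defined in $H_S^*(B)$. The formulas $Sq^iU_c=w_i(V_c)U_c$ hold over $(B,R^\nu)$ for $i\le2$, since $S\to R$ is a homology isomorphism in these degrees. All the formulas below therefore hold over $B$ and pull back to $M$.

By the splitting principle, in degrees at most $3$ we have
$$\operatorname{res}q=(1+x\otimes1+1\otimes x)\big(w(\nu)\otimes w(\nu)\big),\qquad q|_\Delta=(1+t)^c\big(1+(1+t)(\omega^2+\omega t)\big).\tag{4.1}$$
Here $w(\nu)=1+\omega+v+w_3$, with $w_3=Sq^1v+\omega v$.

Since $Sq^1\xi=\xi x^+$, we have $r=\xi q_2$. By Wu's formula,
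$$s:=\rho\beta r=\xi q_3 .$$
Note that $s=0$ on $M$ if $x\in\mathcal D(M)$. By (2.2) and (4.1),
$$ts=\delta\Big((c+1)(x\omega^2t+x\omega t^2)+\tbinom c3xt^3\Big).\tag{4.2}$$
The image of $s$ in $H_S^4$ is $\operatorname{tr}\Lambda$, where $\Lambda\cdot(U\otimes U)=Sq^3(xU\otimes U)$. Explicitly,
$$\Lambda=(xw_3+x^2v)\otimes1+(xv+x^2\omega)\otimes\omega+(x^2+x\omega)\otimes v+x\otimes w_3 .\tag{4.3}$$

*Proof of Lemma 4.4.* Let $n\equiv3\bmod4$. Then $\omega=v=0$ on $\mathbb RP^n$ and $c\equiv1\bmod 4$. So $q_2=0$ by (4.1), and $r=0$. It is classical that $\mathbb RP^n$ embeds in $\mathbb R^{2n-2}$ for these $n\geq7$ [8, 13]. Hence $\mathfrak o(N,x_N)=0$.

Let $n=2i+2$ with $i$ even. Then $x_N=\omega$, and $v$ is the reduction of a generator of $H^2(\mathbb CP^i;\mathbb Z)$. By the product formula, $r=\xi v^++r_1$ with $r_1$ pulled back from $\mathbb RP^2$. The group $H^4_Q(\mathbb RP^2;\mathbb Z_c)$ is infinite cyclic by Poincaré duality, so $\beta r_1=0$. The class $v^+$ is the reduction of an integral transfer. The class $\xi$ is the reduction of a relative Euler class of the line bundle with $w_1=\omega^+$, which has coefficients $\mathbb Z_c$. Thus $\beta r=0$.

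Since $\alpha(n)\geq3$, $i$ is not a power of $2$. So $\bar w_{2i-2}(\mathbb CP^i)=0$, and by [12] the simply connected manifold $\mathbb CP^i$ has an embedding $f$ in $\mathbb R^{4i-2}$. Choose an immersion $g\colon\mathbb RP^2\to\mathbb R^3$ and an embedding $k\colon\mathbb RP^2\to\mathbb R^{4i-2}$. For small $\varepsilon>0$, the map $(p,p')\mapsto(g(p),k(p)+\varepsilon f(p'))$ embeds $N$ in $\mathbb R^{4i+1}=\mathbb R^{2n-3}$. ∎

### 4.2. Homological invariance

Let $K=\bigsqcup M_i$, which we regard as a subspace of $B$ by means of a mapping cylinder. Put
$$H_S^*(B,K)=H^*(SB,SK),\qquad H_Q^*(B,K)=H^*(SB,SK\cup\Delta B),\qquad H^*_\Delta(B,K)=H^*(B,K)[t].$$
These groups form a long exact sequence with coboundary $\delta$. We write $\partial$ for the coboundaries from $K$ to $(B,K)$. For $z\in H^*(B\times B)$, let $z|_K$ be its restriction to $\bigsqcup M_i\times M_i$. Let $z_>$ be the sum of its components of bidegree $(k,l)$ with $k>l$.

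**Lemma 4.5.**

(a) *If $g\in H^m_S(B,K)$ maps to $\operatorname{tr}z\in H_S^m(B)$, then $tg=\partial g'$ for some $g'\in H^m_S(K)$ with $\operatorname{res}g'=z|_K$.*

(b) *For every $g\in H^5_S(B,K)$ there are $y'_d\in H^d(B,K)$ and $y_d\in H^d(K)$ such that*
$$g|_\Delta=\sum_{d\le2}P(y'_d)|_\Delta\,t^{5-2d}+\partial\sum_{d\le2}P(y_d)|_\Delta\,t^{4-2d}.$$

(c) *If $g\in H^4_S(B,K)$ maps to $\operatorname{tr}\Lambda$ and $g|_\Delta=0$, then $tg=0$.*

*Proof.* (a) The maps $\operatorname{res}$ and $\operatorname{tr}$ form a short exact sequence of cochain complexes, whose connecting map is multiplication by $t$. Choose a cochain $z'$, vanishing over $SK$, whose transfer is a cocycle representing $g$. After changing a cocycle for $z$ by a coboundary, we may assume that $\operatorname{tr}z=\operatorname{tr}z'$. Then $z+z'=\operatorname{res}e$ for a cochain $e$, and the coboundary of $e$ represents $tg$. Take $g'$ to be the class of $e|_{SK}$.

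(b) Write the image of $g$ in $H_S^5(B)$ as $\operatorname{tr}z+\sum P(\bar y_d)t^{5-2d}$. It vanishes on $\Delta K$, so by (2.1) each $\bar y_d$ vanishes on $K$ and lifts to a relative class $y'_d$. Subtracting $\sum P(y'_d)t^{5-2d}$, we may assume that $g$ maps to $\operatorname{tr}z$.

Now $z|_K$ is symmetric and of odd degree, so it equals $(1+\tau)z_>|_K$. The class $g'$ of (a) therefore differs from $\operatorname{tr}z_>|_K$ by a multiple of $t$. Hence $tg=\partial\sum P(y_d)t^{5-2d}$ for some $y_d$. Restrict to $\Delta$ and divide by $t$.

(c) Again $\Lambda|_K$ is symmetric. Its component of bidegree $(2,2)$ is a decomposable tensor by (4.3), so on each $M_i\times M_i$ it has the form $y\otimes y$. Therefore $g'=\operatorname{tr}\Lambda_>|_K+\sum P(y_d)t^{4-2d}$ for some $y_d\in H^d(K)$, and
$$tg=\partial\sum P(y_d)t^{4-2d}.$$
This class vanishes on $\Delta$. The coefficients of $t^4$, $t^3$ and $t^2$ give in turn $\partial y_0=\partial y_1=\partial y_2=0$. So each $y_d$ extends to $B$, and $tg=0$. ∎

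*Proof of Proposition 4.2.* Let $K'\subset K$ be the union of the manifolds of type (a), and let $\mathfrak o$ be the sum in question. We first express $\mathfrak o$ as a relative characteristic number.

Let $E'$ be the fibre of $R^\nu\to H\mathbb Z^\omega$. Its fibres are $\Sigma H\mathbb Z/2$, so $Q_j(B,E')$ has no homotopy below degree $3$. By hypothesis, the image of $\sum u_i$ in $\pi_nY(B,R^\nu)$ comes from $\pi_nY(B,E')$. Hence there is a class
$$W\in\pi_{n+1}\big(Y(B,R^\nu),\,Y(K,S^\nu)\vee Y(B,E')\big)$$
whose boundary has the components $u_i$ on $K$. Since $E'\to H\mathbb Z^\omega$ is canonically null, $h$ ignores the summands with coefficients $E'$. In particular $hW\in H_{n+1}(B,K;\mathbb Z^\omega)$.

The spectrum $Q_j$ of the disjoint union of $(K,S^\nu)$ and $(B,E')$ is the wedge of
$$Q_j''=\bigvee_iQ_j(M_i)\vee Q_j(B,E')$$
and of cross terms. The cross terms come from induced spectra, so $a$ is null on them. It follows that $\theta_{c-2}(W)=a\theta_{c-3}(W)$ lifts to a class $\psi_2\in\pi_5(Q_{c-2}(B),Q''_{c-2})$.

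Let $Q'_j\subset Q''_j$ be obtained by omitting the summands of type (b). These have $\theta_{c-1}(M_i)=0$ by Lemma 2.2. So $a\psi_2$ lifts to a class $\psi_1\in\pi_4(Q_{c-1}(B),Q'_{c-1})$.

The boundary of $a\psi_1$ is $\eta\gamma$, where $\gamma\in\pi_1Q'_c$ is the sum of the classes $\gamma_i$ of the manifolds of type (a). Thus $a\psi_1$ extends $\gamma$ to a map $S^1\cup_\eta e^3\to Q_c(B)$. The top cell gives a class $\tilde h\in H_3(SB,\Delta B;\mathbb Z_c)$ lifting $h(a\psi_1)$. Since $Sq^2$ detects $\eta$,
$$\mathfrak o=\langle r,\tilde h\rangle .$$

By the definition of $\mathcal D$, the class $\frac12r$ with coefficients in $\mathbb Z_c\otimes\mathbb Q/\mathbb Z$ vanishes on $K'$. It therefore lifts to a class $r'\in H^3_Q(B,K';\mathbb Z_c\otimes\mathbb Q/\mathbb Z)$. By condition (b), $\beta r'$ lifts to $H^4_Q(B,K;\mathbb Z_c)$. Let $\Gamma\in H^4_Q(B,K)$ be the reduction of such a lift. By (2.3),
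$$\tfrac12\mathfrak o=\langle r',\beta\rho h\psi_1\rangle=\tfrac12\langle\rho\beta r',\rho h\psi_1\rangle=\tfrac12\langle t\Gamma,\rho h\psi_2\rangle .$$

The image of $\Gamma$ in $H_Q^4(B)$ is $s$. By Lemma 4.5(c), $t\Gamma$ maps to zero in $H^5_S(B,K)$. Thus $t\Gamma=\delta Z$, where $Z=\sum_{d\le4}Z_dt^{4-d}$ with $Z_d\in H^d(B,K)$. Lemma 2.3 now gives
$$\mathfrak o=\sum_{d\le4}\langle\chi Sq^{n+1-d}Z_d,\rho hW\rangle.\tag{4.4}$$

We show that this sum vanishes. Equation (3.1) holds for $Z$, because $\Gamma$ lifts to $\mathbb Z_c$. So $(Sq^1+(c+1)t)Z$ has the form described in Lemma 4.5(b). Comparing the coefficients of $t^0$ and $t^1$, we find $y\in H^2(K)$ and $y'\in H^2(B,K)$ with
$$Sq^1Z_4=\partial Sq^2y,\qquad(c+1)Z_4=Sq^1(Z_3+\partial y)+Sq^2y'.\tag{4.5}$$

*Suppose that $n$ is even.* By the second equation in (4.5), every $Z_d$ is a sum of Steenrod operations on classes of degree at most $3$. As $\alpha(n+1)\ge4$, all the terms of (4.4) vanish by Lemma 2.1(a).

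*Suppose that $n$ is odd.* Let $\epsilon=\binom c3\bmod2$, which is non-zero exactly when $n\equiv1\bmod4$. On $\Delta B$ we have $xt^3+x^4=P(x)t^2+P(x^2)$. By (4.2), the image of $Z$ in $H^4_\Delta(B)$ is therefore
$$\epsilon x^4+\sum_{d\le 2} P(\bar y_d)|_\Delta\,t^{4-2d}$$
for some $\bar y_d\in H^d(B)$. This class vanishes on $K$, and the coefficients of $t^4$, $t^3$ and $t^2$ show that each $\bar y_d$ does too. We subtract from $Z$ the corresponding expression in relative lifts of the $\bar y_d$. This does not change $\delta Z$, so (4.4) and (4.5) still hold, and now $Z$ maps to $\epsilon x^4$.

For $d\le3$, the class $Z_d$ is now the coboundary of a class of degree at most $2$ on $K$. Its term in (4.4) vanishes by Lemma 2.1(a). For the last term, Lemma 2.1 and (4.5) give
$$\chi Sq^{n-3}Z_4=\partial\Phi Sq^2y+(\Phi'Z_4)^2=(\Phi'Z_4)^2 .$$
The image of $\Phi'Z_4$ in $H^{(n+1)/2}(B)$ is $\epsilon\Phi'(x^4)$. If $\epsilon\neq0$, then $(n+1)/2$ is odd, whereas the Steenrod algebra sends $x^4$ into even degrees. So this image is zero in all cases. A relative class with zero absolute image has square zero, and hence $\mathfrak o=0$. ∎

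### 4.3. The characteristic numbers

*Proof of Proposition 4.3.* The class $[M,x]-[M,0]$ lies in the kernel of $H_n(B;\mathbb Z^\omega)\to H_n(B_0;\mathbb Z^\omega)$. The reduced chain complex of $\mathbb RP^\infty$ is a sum of complexes $\mathbb Z\xrightarrow{2}\mathbb Z$, so this kernel injects into mod $2$ homology.

The class is therefore determined by the products $x^jp\in H^n(M)$, where $j\ge1$ and $p$ is a monomial in $\omega$, $v$, $Sq^1v$, $Sq^2Sq^1v,\dots$. We call these the *numbers* of $(M,x)$. We may assume that $x\ne0$.

We shall use the Wu relations $Sq^k(zU)=0$ for $z\in H^{n-k}(M)$, that is,
$$Sq^1z+\omega z=0\quad(|z|=n-1),\qquad Sq^2z+\omega Sq^1z+vz=0\quad(|z|=n-2).\tag{4.6}$$

**Case 1: $\omega=0$.** The image of $r$ in $H^3(M\times M)$ is $(1+\tau)(xv\otimes1+x\otimes v)$, and it vanishes on integral homology. Evaluating on cross products shows that $xv$ vanishes on $H_3(M;\mathbb Z)$ and $v$ vanishes on $H_2(M;\mathbb Z)$. So $v$ and $xv$, like $x^2$, are reductions of integral torsion classes. In particular $Sq^1v=0$, and the numbers are the products $x^jv^i$.

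Since $H^n(M;\mathbb Z)$ is torsion free, all of them vanish except possibly $x^n$ with $n$ odd. If $n\equiv1\bmod4$, then (4.6) for $z=x^{n-2}$ gives $x^n=x^{n-2}v=0$. So the numbers are all zero, or else $n\equiv3\bmod4$ and they are those of $(\mathbb RP^n,x_N)$.

In the remaining cases $\omega\ne0$, and we use that $s=0$. Then $\Lambda$ is symmetric, so (4.3) gives
$$(xv+x^2\omega)\otimes\omega=w_3\otimes x,\qquad(x^2+x\omega)\otimes v=v\otimes(x^2+x\omega).\tag{4.7}$$
If $n$ is even, then by (4.2) the class $x\omega^2t+x\omega t^2$ extends over $SM$. By (2.1) it must equal $P(x\omega)|_\Delta$. So $Sq^1(x\omega)=x\omega^2$, which means that
$$x^2\omega=0\qquad(n\text{ even}).\tag{4.8}$$

**Case 2: $x=\omega\ne0$.** By (4.7), $w_3=\omega v+\omega^3$, so $Sq^1v=\omega^3$. Hence $\omega^4=Sq^1Sq^1v=0$ and $Sq^2Sq^1v=0$. The numbers reduce to the products $\omega^jv^i$ with $1\le j\le3$.

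If $n=2i+1$, then (4.6) for $z=\omega^2v^{i-1}$ gives $\omega^3v^{i-1}=0$. The relation for $z=v^i$ then gives $\omega v^i=0$.

If $n=2i+2$, then $\omega^3=Sq^1v=0$ by (4.8), and only $\omega^2v^i$ remains. Relation (4.6) for $z=\omega^2v^{i-1}$ gives $i\,\omega^2v^i=0$. So if this number is non-zero, then $i$ is even. The manifold $N=\mathbb RP^2\times\mathbb CP^i$ also satisfies $x_N=\omega$, $\omega^3=Sq^1v=0$ and $\omega^2v^i\ne0$. Hence it has the same numbers.

**Case 3: $\omega\ne0$ and $x\neq\omega$.** Now $x$ and $\omega$ are linearly independent, so (4.7) gives $xv=x^2\omega$ and $w_3=0$. Thus $Sq^1v=\omega v$, and
$$0=Sq^1(xv+x^2\omega)=x^3\omega .$$
The numbers therefore reduce to $x^n$, $x\omega^{n-1}$ and $x^2\omega^{n-2}$.

Let $n$ be even. The third number vanishes by (4.8). Relation (4.6) for $z=x^{n-1}$ and for $z=x\omega^{n-2}$ then kills the first two.

Let $n$ be odd. Relation (4.6) for $z=x^2\omega^{n-3}$ kills the third number. If $n\equiv1\bmod4$, the relations for $z=x^{n-2}$ and $z=x\omega^{n-3}$ kill the first two.

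It remains to show that $x\omega^{n-1}=0$ when $n\equiv3\bmod4$. The numbers are then zero or those of $(\mathbb RP^n,x_N)$. The second equation of (4.7) leaves three possibilities.

* If $x^2=x\omega$, then $x\omega^3=x^3\omega=0$.
* If $v=x^2+x\omega$, then (4.6) for $z=\omega^{n-1}$ gives $\omega^n=0$. The relation for $z=\omega^{n-2}$ then gives $x\omega^{n-1}=x^2\omega^{n-2}=0$.
* If $v=0$, then $x^2\omega=0$, and (4.1) gives $q_3=\operatorname{tr}(x\omega\otimes\omega)$. Hence
$$0=s=\operatorname{tr}\big(\operatorname{res}\xi\cdot(x\omega\otimes\omega)\big).$$
By the Gysin sequence, $\operatorname{res}\xi\cdot(x\omega\otimes\omega)$ is the pull-back of a class in $H^4_Q(M)$. Such a class maps to a transfer in $H^4_S(M)$. So the image $x\omega\otimes x\omega\in H^4(M\times M)$ has the form $(1+\tau)z$, which forces $x\omega=0$.

This completes the proof of Proposition 4.3, and with it the proofs of Theorems 4.1, 1.1 and 1.3. ∎
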